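\documentclass[12pt,reqno]{article}

\title{Local Limits of Planar Triangulations\\ with Bounded Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\m}{{\mathsf m}}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\newcommand{\sw}{{\mathsf w}}
\newcommand{\su}{{\mathsf u}}
\newcommand{\sfs}{{\mathsf s}}
\newcommand{\ff}{{\mathfrak f}}

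\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}

\newcommand{\note}{{\medskip\noindent \bf Note.\ }}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large $M$, the uniform measure on rooted
triangulations of the sphere with $n$ vertices and all degrees at most $M$
is shown to converge weakly as $n\to\infty$. This proves a conjecture of
Benjamini and Schramm for all but finitely many $M$. More generally, the
existence of the limit, its one endedness and the counting exponent $5/2$
persist under every sufficiently weak interaction of finite range.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Does a large random triangulation have a local limit when there is no
formula to count it?

Angel and Schramm \cite[Theorem 1.8]{AS} proved that the uniform measures on
rooted triangulations of the sphere converge to a measure on triangulations
of the plane, the law of the uniform infinite planar triangulation (UIPT).
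They also recorded two conjectures, which they attribute to Benjamini and
Schramm \cite{BS}. One is the recurrence of the UIPT, since proved by
Gurel-Gurevich and Nachmias \cite{GN}. The other \cite[Conjecture 1.11]{AS}
is that for each $M\ge6$ the convergence still holds when all degrees are
conditioned to be at most $M$. For these measures tightness is automatic,
and simulations suggest that they behave like the unconditioned ones
\cite{BCT}. The difficulty is that the usual recursion for counting
triangulations no longer closes, since it has to remember the degree of
every boundary vertex.

The theorem of Angel and Schramm has been extended in many directions. Local
limits are known for quadrangulations \cite{Kri}, for maps with weights on
the face degrees \cite{BjSt,Ste}, for planar graphs \cite{Stu}, and for maps
carrying an FK or an Ising model \cite{She,AMS}. These proofs rest on a
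bijection or on exact enumeration. Budzinski and Louf \cite{BL} treat
triangulations of high genus, and Budzinski \cite{Bud} treats triangulations
with a vanishing density of defects, by classifying the possible limits
through a spatial Markov property in which a boundary is described by its
length alone. A bound on the degrees destroys that property. Triangulations
with certain \emph{lower} bounds on the degrees were counted by Bernardi
\cite{Ber}. The case $M=6$ is of a different nature: at most twelve vertices
have degree below $6$, and the number of triangulations grows only
polynomially \cite{Thu}. When all degrees are $5$ or $6$, Liu, Xiang and Zou
\cite{LXZ} recently proved that the duals converge to the hexagonal lattice.
We know of no $M\ge7$ for which the conjecture had been proved.

Here we prove it for all large $M$. The constraint is treated as a
perturbation of the uniform measure, and the proof applies to any weak
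perturbation of finite range. Such a perturbation acts at a positive
fraction of the vertices, so the conclusion cannot be read off from the
uniform model by absolute continuity.

\medskip

The method is to expand the weight of a triangulation as a sum over sets of
marked vertices, and to run Tutte's recursion \cite{Tut}, removing a whole
cluster of marks whenever one is met. This adds infinitely many terms, of
both signs, to Tutte's equation. The main estimate is that their sum
converges slightly \emph{beyond} the critical point of the uniform model.
The equation then defines an analytic curve near the place where the
generating function is singular, and the type of the singularity can be read
from that curve.

Several ingredients have a history. Cluster expansions for spins on random
triangulations at high temperature were introduced by Malyshev \cite{Mal},
and maps built from pieces with several holes are the stuffed maps of Borot
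\cite{Bor}. Solving an equation of Tutte's kind through the singular points
of a curve is the quadratic method, in the form given to it by
Bousquet-M\'elou and Jehanne \cite{BMJ}. Drmota, Noy and Yu \cite{DNY} used
the resulting system to explain the exponent $5/2$ for a class of positive
equations. Closest to Section~\ref{sec:sing} is the work of Drmota and
Hainzl \cite{DH}, who perturb such equations by terms of higher order and
deduce a central limit theorem for patterns that cannot overlap themselves.

Section~\ref{sec:count} collects the facts about the uniform model that are
needed. Section~\ref{sec:deg} bounds the total degree of connected sets of
vertices. In Section~\ref{sec:clusters} we derive the perturbed equation,
and in Section~\ref{sec:sing} we find the singularity of its solution. The
limit is constructed in Section~\ref{sec:limit}, and Section~\ref{sec:clt}
contains a central limit theorem.

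\subsection{Definitions}

We use the terminology of \cite{AS}. A triangulation is of \emph{type II} if
it has no loops, and of \emph{type III} if it has neither loops nor multiple
edges. One of the two types is fixed throughout, and we set
\[
\sigma=0 \text{ for type II},\qquad \sigma=1 \text{ for type III}.
\]
Maps are considered up to orientation preserving homeomorphisms. A
triangulation of the sphere is rooted at a directed edge. A triangulation of
a $p$-gon, $p\ge2+\sigma$, has at least one triangle, its boundary
$\partial T$ is a simple cycle of length $p$, and it is rooted at a boundary
edge. The vertices not on the boundary are \emph{internal}, and $|T|$ is
their number. For the sphere, $\partial T=\emptyset$.

The degree $\deg v$ is the number of edges at $v$. For a set $A$ of
vertices, $\deg A=\sum_{v\in A}\deg v$, the submap induced on $A$ is $T[A]$,
and $N_r(A)$ is the set of vertices within distance $r$ of $A$. We call $A$
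connected if $T[A]$ is. For $r\ge1$, the ball $B_r(v)$ consists of the
triangles having a vertex in $N_{r-1}(v)$, with their edges and vertices. We
write $B_r$ for the rooted ball about the root vertex. Weak convergence
refers to the local topology, in which two rooted triangulations are close
if their balls $B_r$ agree for a large $r$.

Let the vertices carry independent random variables $\xi_v$ with a common,
arbitrary, law. We call them \emph{spins}. They may be ignored by a reader
who is interested only in degrees.

\begin{defn}\label{def:weak}
An \emph{interaction of range $R\ge1$} is a rule $\phi$ that assigns to each
vertex $v$ a complex number $\phi_v$, depending only on the isomorphism
class of $(B_R(v),v)$ and, measurably, on the spins in $N_{R-1}(v)$. It is
\emph{$\ep$-weak} if always
\[
|\phi_v-1|\le \ep\exp(\ep\deg v).
\]
\end{defn}

The weight of a rooted triangulation $T$ of the sphere and the partition
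function are
\[
W(T)=\E\prod_v\phi_v ,\qquad W_n=\sum_{|T|=n}W(T),
\]
where $\E$ averages over the spins. If $\phi\ge0$ and $W_n>0$, let
$\tau^\phi_n$ be the probability measure that gives mass $W(T)/W_n$ to each
$T$ with $n$ vertices. A superscript $0$ will refer to the uniform model
$\phi\equiv1$. Thus $\tau^0$ is the law of the UIPT. The classical
enumeration (see \cite[Section 2.1]{AS}) gives
\begin{equation}\label{eq:classical}
W^0_n\sim c_0\,x_c^{-n}n^{-5/2},\qquad c_0>0,
\end{equation}
where $x_c=2/27$ for type II and $x_c=27/256$ for type III.

The letter $C$ and the notation $O(\cdot)$ stand for constants that depend
only on the type and on $R$, unless a subscript says otherwise.

\subsection{Main Results}

\begin{thm}\label{thm:bounded}
There is an $M_0$ such that the following holds for both types and every
$M\ge M_0$. The uniform measure on rooted triangulations of the sphere with
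$n$ vertices and all degrees at most $M$ converges weakly, as $n\to\infty$,
to a probability measure on one ended infinite triangulations. The number of
these finite triangulations is asymptotic to $c_M\rho_M^{-n}n^{-5/2}$ for
some $c_M,\rho_M>0$. As $M\to\infty$, the limit measure converges to the law
of the UIPT.
\end{thm}

This is a special case of the next two theorems.

\begin{thm}\label{thm:count}
For every $R$ there is an $\ep_R\in(0,1)$ such that for each $\ep$-weak
interaction of range $R$ with $\ep\le\ep_R$,
\[
W_n=c\,\rho^{-n}n^{-5/2}\bigl(1+O(n^{-1/2})\bigr).
\]
Here $c=c_0+O(\ep)$ and $\rho=x_c+O(\ep)$ depend on $\phi$ but not on $n$,
and are bounded away from $0$.
\end{thm}

\begin{thm}\label{thm:limit}
If moreover $\phi\ge0$, then $\tau_n^\phi$ converges weakly to a probability
measure $\tau^\phi$ on infinite triangulations. A sample of $\tau^\phi$ is
a.s.\ one ended. For every $r$ and $B$,
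\[
|\tau^\phi(B_r=B)-\tau^0(B_r=B)|\le C_B\,\ep .
\]
\end{thm}

The choice $\phi\equiv1$ gives Theorems 1.8 and 1.10 of \cite{AS}. The
indicator of $\deg v\le M$ has range $1$ and is $\ep$-weak with
$\ep=M^{-1}\log M$, which gives Theorem~\ref{thm:bounded}. For type II the
same argument applies if one bounds the number of neighbors of a vertex
instead of the number of its edges. By \cite{BS}, the limit in
Theorem~\ref{thm:bounded} is a.s.\ recurrent.

By convexity,
\begin{equation}\label{eq:convex}
\exp(td)-1\le\ep\exp(\ep d)\qquad\text{for }0\le t\le\ep^2\le1,\ d\ge0.
\end{equation}
Hence the theorems also apply to every spin model with a bounded nearest
neighbor energy at high enough temperature. Since complex weights are
allowed in Theorem~\ref{thm:count}, we obtain a central limit theorem as
well.

\begin{thm}\label{thm:clt}
Let $\phi\ge0$ be an $(\ep_R/2)$-weak interaction of range $R$, and let
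$h_v$ be a real function of $(B_R(v),v)$ with $|h_v|\le\deg v$. There are
$\mu\in\mathbb R$ and $\nu\ge0$ such that under $\tau^\phi_n$ the law of
$n^{-1/2}(\sum_vh_v-\mu n)$ converges to the centered normal law of variance
$\nu$.
\end{thm}

For uniform triangulations $R$ is arbitrary, so this covers the number of
copies of any fixed triangulated disc, whether or not copies can overlap.
Copies that cannot overlap were treated in \cite{GW,DH}. Overlapping
patterns in general planar maps were treated in \cite{DHW,Hai}, and the case
of triangulations is raised in \cite{Hai}. We do not determine when $\nu>0$.

\note Theorem~\ref{thm:bounded} falls short of the full conjecture. We have
not computed $M_0$, and we prove nothing for $6\le M<M_0$. The expansion
below converges only when vertices of degree above $M$ are rare in the
uniform model, so values such as $M=7$ appear to need another idea.

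\section{Counting}\label{sec:count}

\subsection{Classical Results}

A \emph{chord} of a triangulation of a polygon is an edge that is not on the
boundary and has both ends on it. Following Tutte \cite{Tut}, we work with
chordless triangulations, because they can be glued freely.

\begin{lemma}\label{lem:glue}
Let $K$ be a rooted 2-connected planar map without loops, and without
multiple edges in type III. Possibly $K$ has a distinguished outer face, in
which case we assume that its boundary has no chord. Filling all other faces
of $K$ with chordless triangulations is a bijection onto the triangulations
of the sphere, or the chordless triangulations with the same boundary as
$K$, given together with a copy of $K$ as a rooted induced submap.
\end{lemma}

\begin{proof}
The faces of $K$ are bounded by simple cycles, and $K$ is induced exactly
when no filling has a chord. In that case each edge outside $K$ has an end
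that is internal to a filling. Such an edge is not a chord of the outer
boundary, and any edge parallel to it lies in the same filling. So the
gluing preserves the type.
\end{proof}

Let $Z^0_p(x)=\sum x^{|T|}$, the sum being over the chordless triangulations
of a $p$-gon, and let
\[
F^0(x,y)=\sum_{m\ge\sigma}Z^0_{m+2}(x)\,y^m .
\]
If $T$ is chordless and is not a single triangle, then the vertex $o$
opposite the root edge is internal. The inner faces of
$T[\partial T\cup\{o\}]$, other than the root triangle, form a nonempty
sequence. Each is bounded by two edges at $o$ and by $m\ge\sigma$ boundary
edges, and the numbers $m$ add up to $p-1$. Every sequence whose sum exceeds
$\sigma$ occurs. Lemma~\ref{lem:glue} therefore gives Tutte's equation
\begin{equation}\label{eq:tutte}
G_0\bigl(x,w^0(x),y,F^0(x,y)\bigr)=0,\qquad
G_0(x,w,y,u)=y^2-yu+\frac{xu}{1-u}-wy^\sigma ,
\end{equation}
where $w^0$ is the coefficient of $y^\sigma$ in $xF^0/(1-F^0)$.

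For $y\ne0$ the system $G_0=\partial_yG_0=\partial_uG_0=0$ is equivalent to
\[
wy^\sigma=y(y-u^2),\qquad \sigma w=2y-u,\qquad x=y(1-u)^2 .
\]
Its solutions are $(x,w,y)=(\sx_0(u),\sw_0(u),\sy_0(u))$, as in the table
below. The derivative $\sx_0'$ is positive on $[0,u_c)$ and has a simple
zero at $u_c$, and $x_c,w_c,y_c$ are the values of the three polynomials at
$u_c$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc|cccc}
 &\sx_0&\sw_0&\sy_0&u_c&x_c&w_c&y_c\\ \hline
\text{II}&\frac12u(1-u)^2&\frac14u^2(1-2u)&\frac12u
 &\frac13&\frac2{27}&\frac1{108}&\frac16\\
\text{III}&u(1-u)^3&u(1-2u)&u(1-u)
 &\frac14&\frac{27}{256}&\frac18&\frac3{16}
\end{array}
\]
Write $Z^c_p=Z^0_p(x_c)$ and $F^c(y)=F^0(x_c,y)$. The \emph{kernel} is the
value of $\partial_uG_0$ on the solution:
\[
k(x,y)=-y+x\bigl(1-F^0(x,y)\bigr)^{-2}.
\]
The next lemma is a standard application of the quadratic method. We include
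the proof in order to have both types in the form required later.

\begin{lemma}\label{lem:classical}
\begin{enumerate}
\item $F^0(x_c,y_c)=u_c$ and $w^0(x_c)=w_c$.
\item $C^{-1}\le Z_p^c\,y_c^{\,p}\,p^{5/2}\le C$ for all $p\ge2+\sigma$.
\item If $|x|\le x_c$ and $x\ne x_c$, then $k(x,\cdot)$ has exactly one zero
$t(x)$ in $|y|\le y_c$. It is simple, and $|t(x)|<y_c$. As $x\uparrow x_c$,
we have $t(x)\uparrow y_c$ and $\theta(x):=F^0(x,t(x))\uparrow u_c$, with
$\sx_0(\theta(x))=x$.
\item $k(x_c,\cdot)$ has no zero in $|y|<y_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define first $t(x)=x+\cdots$ as the power series that solves
$t=x(1-F^0(x,t))^{-2}$, and let $\theta=F^0(x,t(x))$. Both have nonnegative
coefficients. Differentiating \eqref{eq:tutte} in $y$ shows that
$(x,w^0,t,\theta)$ solves the system above, so
$(x,w^0,t)=(\sx_0,\sw_0,\sy_0)(\theta)$. The inverse of $\sx_0$ is analytic
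along $[0,x_c)$. By Pringsheim's theorem and monotone convergence, $\theta$
converges at $x_c$ and $\theta(x_c)=u_c$. Hence $t(x_c)=y_c$, and (1)
follows.

The series $(1-F^0)^{-2}$ has nonnegative coefficients, and those of $1$,
$y$ and $xy$ are positive. So for $x$ as in (3) and $|y|=y_c$,
\[
|x(1-F^0)^{-2}|<x_c(1-u_c)^{-2}=y_c .
\]
Rouch\'e's theorem now gives (3).

Let $v=1-F^c(y)$ and $q=x_c+y+w_cy^\sigma-y^2$. At $x=x_c$, equation
\eqref{eq:tutte} reads $yv+x_c/v=q$. For both types it follows that
\[
\bigl(v\,k(x_c,y)\bigr)^2=(x_c/v-yv)^2=q^2-4x_cy=(y_c-y)^3(9y_c-y).
\]
This proves (4), and shows that $2yv=q-(y_c-y)^{3/2}(9y_c-y)^{1/2}$. Thus
$Z^c_p\,y_c^{\,p}p^{5/2}$ has a finite nonzero limit. Each $Z^c_p$ is
positive, since a wheel is chordless, and (2) follows.
\end{proof}

\subsection{A Stability Lemma}

We will use the implicit function theorem in the following uniform version.

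\begin{lemma}\label{lem:ift}
Let $\X\subset\C^d$ be compact, and let $\psi_0$ be a continuous map from
$\X$ to a complex Banach space. Let $\Psi_0(z,\psi)$ be a Banach valued
analytic function on an open neighborhood $\Omega$ of the graph of $\psi_0$.
Suppose that on this graph $\Psi_0=0$ and $\partial_\psi\Psi_0$ is
invertible. Then $\psi_0$ extends analytically to an open set $U\supset\X$,
and there is a \emph{tube}
\[
\{(z,\psi): z\in U,\ \|\psi-\psi_0(z)\|<b\}\subset\Omega
\]
with the following property. If $\Psi$ is analytic on $\Omega$ and
$\sup_\Omega\|\Psi-\Psi_0\|\le\ep$, with $\ep$ small enough, then the zeros
of $\Psi$ in the tube form the graph of an analytic function
$\psi=\psi_0+O(\ep)$ on $U$. The tube and the constants do not depend on
$\Psi$.
\end{lemma}

\begin{proof}
For $z_0\in\X$ let $L=\partial_\psi\Psi_0(z_0,\psi_0(z_0))$. By compactness
there are $b,b'>0$, independent of $z_0$, such that for $|z-z_0|<b'$ the map
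$\psi\mapsto\psi-L^{-1}\Psi_0(z,\psi)$ is defined and $\frac14$-Lipschitz on
the ball of radius $4b$ about $\psi_0(z_0)$, and moves the center by less
than $b/4$. We may also assume that $\psi_0$ varies by less than $b$ over
distances $2b'$. Replace $\Psi_0$ by $\Psi$. By Cauchy's estimate, for small
$\ep$ the map is $\frac12$-Lipschitz on the ball of radius $3b$, and it
moves the center by less than $b/2$. It therefore has a unique fixed point
in that ball. The fixed point is within $b$ of the center, is analytic in
$z$, and is within $O(\ep)$ of the one for $\Psi_0$. By uniqueness it does
not depend on $z_0$.
\end{proof}

\section{Degree Estimates}\label{sec:deg}

This section concerns the uniform model only. Let $\cC$ consist of the
rooted triangulations of the sphere and the chordless triangulations of
polygons other than the single triangle. Each $T\in\cC$ has a \emph{root
corner}. For the sphere it is the corner at the root vertex to the left of
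the root edge, and for a polygon it is the corner opposite the root edge.
Its vertex $o$, the \emph{origin}, is internal. Define a measure on $\cC$ by
\[
\m(T)=x_c^{|T|}\ \text{ for the sphere},\qquad
\m(T)=x_c^{|T|}y_c^{\,p-1}\ \text{ for a $p$-gon}.
\]
By \eqref{eq:classical} and Lemma~\ref{lem:classical}(1), its total mass
$\m(\cC)$ is finite. An \emph{animal} in $T$ is a connected set of internal
vertices that contains $o$.

The first lemma uses the fact that a vertex of large degree can be split in
exponentially many ways. Splitting arguments of this kind were used by
McDiarmid and Reed \cite{MR} to bound the maximal degree of a random planar
graph.

\begin{lemma}\label{lem:animal}
There is a $\kappa>1$ such that for all $k,d\ge1$,
\[
\Sigma(k,d):=\sum_{T\in\cC}\m(T)\,
\#\{\text{animals }A:\ |A|=k,\ \deg A=d\}\le C^k\kappa^{-d}.
\]
\end{lemma}

\begin{proof}
Let $v$ be an internal vertex and $J$ a set of $j\ge3$ edges at $v$. These
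edges divide the triangles at $v$ into $j$ fans. Slit the edges of $J$ open,
so that $v$ is replaced by new vertices $v_1,\dots,v_j$, one for each fan.
Add the cycle $v_1\cdots v_j$, and inside it a vertex joined to all the
$v_i$, which we again call $v$. Each slit has become a triangle, and the
number of internal vertices has grown by $j$. No loop or chord is created,
and no multiple edge if there was none. All the old triangles survive, so we
may keep the root corner. Given $v$, the operation is undone by contracting
the wheel about $v$ and closing the $j$ resulting digons. This also recovers
$J$.

Let $(T,A)$ be counted by $\Sigma(k,d)$. A loopless planar graph is
6-colorable, so we can choose, by some fixed rule, an independent set
$I\subset A$ with $\deg I\ge d/6$. For each $v\in I$ take a set $J_v$ of
edges at $v$, either empty or of size at least $3$. Apply the operation at
all vertices of $I'=\{v\in I:J_v\neq\emptyset\}$. These vertices share no
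triangle, so the operations do not interfere. Call the result $T'$. For some
constant $c\in(0,1)$, the sum of $\m(T')/\m(T)$ over the choices of the sets
$J_v$ is
\[
\prod_{v\in I}\Bigl(1+\sum_{j\ge3}\binom{\deg v}{j}x_c^{\,j}\Bigr)
\ge c^k(1+x_c)^{d/6}.
\]

The triple $(T',A,I')$ determines $T$, $A$ and the sets $J_v$. To bound the
number of triples with a given $T'$, take a spanning tree of $T[A]$. An edge
of this tree with an end $v\in I'$ can be replaced in $T'$ by a path through
one of the $v_i$. The origin of $T'$ is $o$ or a neighbor of $o$. So $A$
lies in an animal $A'$ of $T'$ that has at most $2k$ vertices, each of which
is new or is in $A$. Every vertex of $N_1(A')$ is new or belongs to the set
$N_1(A)$ of $T$. Hence $|N_1(A')|\le k+2d\le3d$.

In site percolation on $T'$ with parameter $q$, such a set $A'$ is the open
cluster of the origin with probability at least $q^{2k}(1-q)^{3d}$. These
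events are disjoint, so there are at most $q^{-2k}(1-q)^{-3d}$ possible sets
$A'$. Each contains at most $3^{2k}$ pairs $I'\subset A$. Altogether,
\[
c^k(1+x_c)^{d/6}\,\Sigma(k,d)\le\m(\cC)\,(3/q)^{2k}(1-q)^{-3d}.
\]
Choose $q$ so small that $\kappa=(1+x_c)^{1/6}(1-q)^3>1$.
\end{proof}

Let $N_j^\circ(A)$ be the $j$-neighborhood of $A$ in the graph induced on
the internal vertices.

\begin{lemma}\label{lem:thick}
For each $j\ge0$ there are $\kappa_j>1$ and $C_j$ such that for all $k\ge1$,
\[
\sum_{T\in\cC}\m(T)\sum_{\substack{A\text{ animal}\\|A|=k}}
\kappa_j^{\deg N_j^\circ(A)}\le C_j^{\,k}.
\]
\end{lemma}

\begin{proof}
For $j=0$ take $\kappa_0=\kappa^{1/2}$ and use Lemma~\ref{lem:animal}.
Suppose the claim holds for $j$. Let $L\geq 1$ be a large constant and
$\kappa_{j+1}=\kappa_j^{1/L}\le\kappa^{1/2}$. Write $A'=N^\circ_{j+1}(A)$.
The terms with $\deg A'\le L\deg N_j^\circ(A)$ contribute at most $C_j^k$.
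In the other terms,
\[
|A'|\le2\deg N^\circ_j(A)\le (2/L)\deg A' .
\]
The set $A'$ is an animal, and it arises from at most $2^{|A'|}$ sets $A$.
By Lemma~\ref{lem:animal} these terms contribute at most
\[
\sum_{d\ge1}\ \sum_{i\le2d/L}(2C)^i\kappa^{-d/2},
\]
which is a finite constant if $L$ is large enough.
\end{proof}

\section{Clusters}\label{sec:clusters}

From now on $\phi$ is an $\ep$-weak interaction of range $R$.

\subsection{The Decomposition}

Call a vertex \emph{deep} if its distance from the boundary is at least $R$.
On the sphere all vertices are deep. The number $\phi_v$ is defined at each
deep vertex, and we extend the weight to triangulations of polygons by
\begin{equation}\label{eq:expand}
W(T)=\E\prod_{v\text{ deep}}\phi_v=\sum_{S'}\E\prod_{v\in S'}(\phi_v-1).
\end{equation}
Here $S'$ runs over all sets of deep vertices. Let
$Z_p(x)=\sum W(T)x^{|T|}$, the sum being over the chordless triangulations
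of a $p$-gon, and let
\[
F(x,y)=\sum_{m\ge\sigma}Z_{m+2}(x)\,y^m .
\]
For the moment these are formal power series.

We group the terms of \eqref{eq:expand} according to the part of $S'$ that
is linked to the origin. Fix $r\ge0$. The \emph{seed} of $T\in\cC$ is
$O=N_r(o)$ for the sphere, and $O=\{o\}$ for a polygon.

\begin{defn}\label{def:attached}
A set $S$ of deep vertices of $T\in\cC$ is \emph{attached} if the set
$Q=O\cup N_{R-1}(S)$ is connected and, in the case of a polygon,
$o\in N_{R-1}(S)$. We then put $K=T[N_1(Q)\cup\partial T]$.
\end{defn}

The empty set is attached on the sphere but not in a polygon. The set $Q$ is
an animal. The triangles that meet it are connected to one another through
common edges, so their union is 2-connected. This union has vertex set
$N_1(Q)$ and contains the root edge. It follows that $K$ is 2-connected.

In a polygon, a \emph{contact} is a boundary vertex that is adjacent to an
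internal vertex of $K$. Both ends of the root edge are contacts. The
contacts divide the rest of the boundary into one or more \emph{arcs}. The
internal vertices of $K$ form the connected set $N_1^\circ(Q)$, and each
contact is joined to this set, so distinct arcs lie on distinct inner faces
of $K$. The inner faces of $K$ are thus of three kinds:
\begin{itemize}
\item faces with a vertex in $Q$, which are triangles of $T$;
\item \emph{holes}, which have no vertex in $Q$ and no boundary edge;
\item \emph{gaps}, which have no vertex in $Q$, and are bounded by an arc
and a path of $\ell\ge2$ edges that are not on the boundary.
\end{itemize}
On the sphere there are no arcs and no gaps.

\begin{defn}
The \emph{cluster} $\Gamma=\Gamma(T,S)$ is the rooted map obtained from $K$
by replacing each arc by a single edge, with the set $S$ marked.
\end{defn}

Let $e(\Gamma)$ be the number of edges of $\Gamma$, let $n(\Gamma)$ be the
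number of its internal vertices, and let $b(\Gamma)$ be the number of arcs
that do not lie on gaps. Each such arc is a single edge of $T$. The cluster
determines $O$, $Q$ and the balls $B_R(v)$ for $v\in S$. Hence it determines
\begin{equation}\label{eq:zeta}
\zeta(\Gamma)=\E\prod_{v\in S}(\phi_v-1),\qquad\text{and}\qquad
|\zeta(\Gamma)|\le\ep^{|S|}\exp\bigl(2\ep\,e(\Gamma)\bigr).
\end{equation}

\begin{lemma}\label{lem:split}
For a triangulation $T$ of the sphere,
\[
W(T)=\sum_{S\text{ attached}}\zeta(\Gamma(T,S))\prod_iW(T_i),
\]
where the $T_i$ are the fillings of the holes of $K$. For a triangulation
$T\in\cC$ of a polygon the same formula holds, with the fillings of the gaps
included in the product, and with one additional term: the product of the
weights of the fillings of the inner faces of $T[\partial T\cup\{o\}]$.
\end{lemma}

\begin{proof}
If $K$ is a 2-connected induced submap containing $\partial T$, then the
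vertices at distance at least $R$ from $K$ are exactly the deep vertices of
the fillings of its faces. For such a vertex, $\phi_v$ is the same in the
filling as in $T$, and depends only on spins internal to that filling.

In a polygon, $o\notin N_{R-1}(S')$ means that $S'$ is an arbitrary set of
vertices at distance at least $R$ from $\partial T\cup\{o\}$. Since the
spins are independent, these terms of \eqref{eq:expand} add up to the
additional term.

For any other term, let $Q$ be the component of $O\cup N_{R-1}(S')$ that
contains $O$, and let $S=S'\cap Q$. Then $S$ is attached and
$Q=O\cup N_{R-1}(S)$. The sets $S'$ that give a particular $S$ are obtained
by adding to $S$ an arbitrary set of deep vertices at distance at least
$R+1$ from $Q$, that is, of vertices at distance at least $R$ from $K$. The
factors with $v\in S$ depend only on the spins in $Q$. So the sum over these
$S'$ factors as stated.
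\end{proof}

For a series $f=\sum_{m\ge\sigma}f_my^m$ and $\ell\ge2$, set
\begin{equation}\label{eq:D}
D_\ell f=\sum_{m\ge1}f_{\ell+m-2}\,y^m
=y^{2-\ell}\Bigl(f(y)-\sum_{m\le\ell-2}f_my^m\Bigr).
\end{equation}
If the holes of $\Gamma$ have perimeters $p_i$, and the paths that bound its
gaps have lengths $\ell_j$, set
\[
P_\Gamma(x,f)=x^{n(\Gamma)}y^{b(\Gamma)}\prod_if_{p_i-2}\prod_jD_{\ell_j}f .
\]
By Lemma~\ref{lem:glue}, the pairs $(T,S)$ with cluster $\Gamma$ are
obtained, each exactly once, by choosing a length $m\ge1$ for the arc of
every gap and a chordless filling for every hole and gap. These choices do
not affect the triangles at $Q$ or the contacts, so they do not change the
cluster. There is a single restriction: in type III the whole boundary must
not have length $2$. Consequently
\begin{equation}\label{eq:P}
\sum_{(T,S):\,\Gamma(T,S)=\Gamma}x^{|T|}y^{p-1}\prod_iW(T_i)=P_\Gamma(x,F),
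\end{equation}
where $p$ is the length of $\partial T$ and the factor $y^{p-1}$ is absent
for the sphere, except that for a polygon of type III the term in $y^1$ must
be dropped from the right side.

Let
\[
E(x,f)=\sum_{\Gamma}\zeta(\Gamma)P_\Gamma(x,f),
\]
the sum being over the clusters that occur in polygons. Every term is
divisible by $xy$. If $f\in\C[[x,y]]$ has no constant term, then only
finitely many clusters contribute to each monomial. Indeed, the monomial
bounds the number of vertices of $\Gamma$ and the number of its holes of
perimeter $2$, and then Euler's formula bounds $e(\Gamma)$.

\begin{prop}\label{prop:equation}
Let $\Phi(x,w,f)=G_0(x,w,y,f)+E(x,f)$. There is exactly one pair of formal
series $w\in\C[[x]]$ and $f\in y^\sigma\C[[x,y]]$ such that $f(0,y)=y$ and
$\Phi(x,w,f)=0$. In this pair, $f=F$.
\end{prop}

\begin{proof}
Multiply the formula of Lemma~\ref{lem:split} by $x^{|T|}y^{p-1}$ and sum.
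The additional terms are summed as in \eqref{eq:tutte}, and the others by
\eqref{eq:P}. Including the single triangle, we get
\[
yF+wy^\sigma=y^2+\frac{xF}{1-F}+E(x,F),
\]
where $w$ is the coefficient of $y^\sigma$ on the right. For uniqueness,
note that the right side modulo $x^{n+1}$ depends only on $F$ modulo $x^n$.
The left side determines both $w$ and $F$, because $yF$ is divisible by
$y^{\sigma+1}$.
\end{proof}

\subsection{Summability}

Let $D^c_\ell=(D_\ell F^c)(y_c)$, and define the \emph{critical weight} of a
cluster by
\[
\omega(\Gamma)=x_c^{n(\Gamma)}y_c^{b(\Gamma)}
\prod_iZ^c_{p_i}\prod_jD^c_{\ell_j}.
\]

\begin{prop}\label{prop:sum}
There are $\lambda,\Lambda>1$, depending only on $R$ and the type, such that
for all $r\ge 0$, $a\ge1$ and $k\ge0$,
\[
\sum_{\Gamma:\ |O|\le a,\ |S|=k}\lambda^{5e(\Gamma)}\omega(\Gamma)
\le\Lambda^{a+k}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:P} for the uniform model, $\omega(\Gamma)$ is the sum of
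$\m(T)$ over the pairs $(T,S)$ with cluster $\Gamma$, apart from the dropped
term in type III. That term occurs only if there is a single arc, lying on a
gap. It is then the term $m=1$ of $D^c_\ell$, which by
Lemma~\ref{lem:classical}(2) is at most $C$ times the term $m=2$. So it
suffices to bound $\sum_{(T,S)}\m(T)\lambda^{5e(\Gamma(T,S))}$.

Since $Q$ is connected, we can order $S$ so that each set $N_{R-1}(v)$ meets
or is adjacent to $O$ or an earlier such set. Joining the vertices of $S$ in
this order by paths in $Q$, we obtain an animal $A$ with
$O\cup S\subset A\subset Q$ and $|A|\le a+2Rk$. Then
$N_1^\circ(Q)\subset N_R^\circ(A)$. Every edge of $\Gamma$ that is not on
the boundary has an end in $N_1^\circ(Q)$. The number of boundary edges of
$\Gamma$ is the number of contacts, which is at most the number of the other
edges. Therefore
\[
e(\Gamma)\le2\deg N^\circ_R(A).
\]
Each $A$ arises from at most $2^{|A|}$ sets $S$. With
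$\lambda=\kappa_R^{1/10}$, Lemma~\ref{lem:thick} bounds the sum by
$\sum_{j\le a+2Rk}(2C_R)^j$.
\end{proof}

Assume henceforth that $\ep\le1/(2\Lambda)$ and $\exp(2\ep)\le\lambda$. Then
\eqref{eq:zeta} gives
\begin{equation}\label{eq:sum}
\begin{split}
\sum_{\Gamma:\ |O|\le a}|\zeta(\Gamma)|\lambda^{4e(\Gamma)}\omega(\Gamma)
&\le2\Lambda^a,\\
\sum_{\Gamma:\ |O|\le a,\ S\ne\emptyset}
|\zeta(\Gamma)|\lambda^{4e(\Gamma)}\omega(\Gamma)&\le2\Lambda^{a+1}\ep .
\end{split}
\end{equation}

We use the spare powers of $\lambda$ to go past the critical point. Let
$\A_\beta$ be the Banach space of series $f=\sum_{m\ge\sigma}f_my^m$ with
the submultiplicative norm $\|f\|_\beta=\sum|f_m|\beta^m$. Let
$\delta\in(0,\frac16)$ and $y_-=(1-\delta)y_c$. For $\beta\in\{y_-,y_c\}$
consider the open set
\[
\cO_\beta=\Bigl\{(x,f)\in\C\times\A_\beta:\ |x|<(1+\delta)x_c,\ \
\sum_m\bigl(|f_m|-Z^c_{m+2}\bigr)_+\,\beta^m<\delta\Bigr\}.
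\]
On it $\|f\|_\beta<u_c+\delta<\frac12$, so $f/(1-f)$ is an analytic function
of $f$. Note that $\cO_{y_c}\subset\cO_{y_-}$.

We also need to treat the value $f(y)$ as an independent variable $u$. Put
\[
\widehat D_\ell(y,u,f)=y^{2-\ell}\Bigl(u-\sum_{m\le\ell-2}f_my^m\Bigr),
\]
and define $\widehat P_\Gamma(x,y,u,f)$ and $\widehat E(x,y,u,f)$ by using
$\widehat D_\ell$ in place of $D_\ell f$. These scalar functions are
considered on the set
\[
\widehat\cO=\bigl\{|x|<(1+\delta)x_c,\ |y-y_c|<\delta y_c,\
|u-u_c|<\delta,\ \|f-F^c\|_{y_-}<\delta\bigr\}.
\]

\begin{lemma}\label{lem:analytic}
There is a $\delta>0$, depending only on $R$ and the type, such that
$\|P_\Gamma\|_\beta\le\lambda^{3e(\Gamma)}\omega(\Gamma)$ on $\cO_\beta$ and
$|\widehat P_\Gamma|\le\lambda^{3e(\Gamma)}\omega(\Gamma)$ on
$\widehat\cO$, for every cluster. Consequently $E:\cO_\beta\to\A_\beta$ and
$\widehat E:\widehat\cO\to\C$ are analytic, and are $O(\ep)$ uniformly on
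their domains.
\end{lemma}

\begin{proof}
On $\cO_\beta$ we have
\[
|f_{p-2}|\le Z^c_p+\delta\beta^{2-p},\qquad
\|D_\ell f\|_\beta\le D_\ell^c+\delta\beta^{2-\ell}.
\]
The first bound also holds on $\widehat\cO$, with $\beta=y_-$. Let
$\gamma=(1+\delta)/(1-\delta)$. On $\widehat\cO$, changing in turn $u$ to
$u_c$, $f$ to $F^c$ and $y$ to $y_c$ gives
\[
\Bigl|u-\sum_{m\le\ell-2}f_my^m\Bigr|
\le y_c^{\ell-2}D^c_\ell+\delta+\delta\gamma^\ell
+u_c\bigl((1+\delta)^\ell-1\bigr).
\]
Hence $|\widehat D_\ell|\le\gamma^\ell D^c_\ell
+3\delta\ell\gamma^{2\ell}y_c^{2-\ell}$.

By Lemma~\ref{lem:classical}(2), both $Z^c_j$ and $D^c_j$ are at least
$C^{-1}j^{-5/2}y_c^{-j}$, for all indices $j$ that occur. So each of the
ratios
\[
|f_{j-2}|/Z_j^c,\qquad \|D_jf\|_\beta/D^c_j,\qquad |\widehat D_j|/D^c_j
\]
is at most $\gamma^{2j}(1+C\delta j^4)$, with $C$ independent of $\delta$.
Choose $\delta$ so that $\gamma^4\le\lambda$ and
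$1+C\delta j^4\le\lambda^{j/2}$ for all $j\ge1$. Then the ratios are at most
$\lambda^j$, and also $|x|\le\lambda x_c$ and $|y|\le\lambda y_c$. Since
$n(\Gamma)+b(\Gamma)\le e(\Gamma)$ and $\sum p_i+\sum\ell_j\le2e(\Gamma)$,
the bounds on $P_\Gamma$ and $\widehat P_\Gamma$ follow. A cluster in a
polygon has $|O|=1$ and $S\ne\emptyset$. By \eqref{eq:sum}, the series for
$E$ and $\widehat E$ converge uniformly and have size $O(\ep)$.
\end{proof}

Fix this $\delta$, and abbreviate $\cO=\cO_{y_-}$.

\section{The Singularity}\label{sec:sing}

We regard $F(x)=F(x,\cdot)$ as a function of $x$ with values in a space of
series in $y$. Square roots are principal.

\begin{prop}\label{prop:sing}
There are constants $x_+>x_c$ and $s_0,\eta>0$ such that the following holds
when $\ep$ is small enough. There are a number $\rho=x_c+O(\ep)$ and an
analytic function $\F:\{|s|<s_0\}\to\A_{y_-}$ such that:
\begin{enumerate}
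\item $F$ converges near $x=0$ and continues analytically, with values in
$\A_{y_-}$, to the slit disc $\Delta=\{|x|<x_+\}\setminus\rho[1,\infty)$.
There $(x,F(x))\in\cO$.
\item $F(x)=\F(\sqrt{1-x/\rho})$ for $x\in\Delta$ with $|x-x_c|<3\eta$, and
$\F'(0)=0$.
\item $\F=\F^0+O(\ep)$, and the distance from $(\rho(1-s^2),\F(s))$ to the
complement of $\cO$ is at least $C^{-1}$, uniformly in $|s|<s_0$.
\end{enumerate}
\end{prop}

\begin{proof}
As $x\uparrow x_c$, the zero of the kernel reaches the circle $|y|=y_c$, and
the implicit function theorem in $\A_{y_c}$ breaks down. We therefore build
a candidate for $F$ near $x_c$ using the smaller radius $y_-$, solve the
equation away from $x_c$ using the radius $y_c$, and then match the two. All
neighborhoods and tubes below are chosen from the uniform model, before
$\ep$ is.

\medskip\noindent\emph{Step 1: treating $w$ as a parameter.}
Consider $\Phi(x,w,f)=0$ in $\A_{y_-}$. By Lemma~\ref{lem:analytic}, $\Phi$
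is within $O(\ep)$ of $\Phi_0=G_0(x,w,y,f)$. At $(x_c,w_c,F^c)$ the
derivative of $\Phi_0$ in $f$ is multiplication by $k(x_c,\cdot)$. This is
invertible on $\A_{y_-}$ by Lemma~\ref{lem:classical}(4). By
Lemma~\ref{lem:ift}, the solutions in a fixed tube about this point are
given by an analytic function
\[
f=\ff(x,w)=\ff^0(x,w)+O(\ep).
\]
We restrict $(x,w)$ to a fixed neighborhood of $(x_c,w_c)$ on which
$|x-x_c|<\delta x_c/2$ and, for small $\ep$, $\|\ff-F^c\|_{y_-}<\delta/2$.

\medskip\noindent\emph{Step 2: the curve and its singular points.}
On a fixed neighborhood of $(x_c,w_c,y_c,u_c)$ in $\C^4$ define
\[
G(x,w,y,u)=G_0(x,w,y,u)+\widehat E\bigl(x,y,u,\ff(x,w)\bigr).
\]
This function is analytic. On a smaller neighborhood, $G-G_0$ and its first
derivatives are $O(\ep)$. Consider the system
\begin{equation}\label{eq:system}
G=\partial_yG=\partial_uG=0
\end{equation}
in the unknowns $(x,w,y)$, with $u$ as a parameter. For $G_0$, its Jacobian
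at the critical point is
\[
\det\begin{pmatrix}
u_c/(1-u_c)&-y_c^\sigma&0\\
0&-\sigma&2\\
(1-u_c)^{-2}&0&-1
\end{pmatrix}
=\frac{\sigma u_c}{1-u_c}-\frac{2y_c^\sigma}{(1-u_c)^2}.
\]
This equals $-9/2$ for type II and $-1/3$ for type III. By
Lemma~\ref{lem:ift}, the solutions of \eqref{eq:system} in a fixed tube are
\[
(x,w,y)=(\sx,\sw,\sy)(u)=(\sx_0,\sw_0,\sy_0)(u)+O(\ep).
\]

Since $u_c$ is a simple zero of $\sx_0'$, the function $\sx'$ has a zero
$u_*=u_c+O(\ep)$. Set $\rho=\sx(u_*)=x_c+O(\ep)$. On a fixed disc about
$u_c$ we can write
\[
1-\sx(u)/\rho=(u_*-u)^2g(u),
\]
where $g$ is analytic, $g=g^0+O(\ep)$ by the maximum principle, and
$g^0(u_c)>0$. On a smaller disc put $\sfs(u)=(u_*-u)\sqrt{g(u)}$.
Lemma~\ref{lem:ift}, applied to the equation $\sfs(u)=s$, gives an inverse
$\su(s)=\su^0(s)+O(\ep)$ on a fixed disc $|s|<s_0$, with $\su(0)=u_*$.
Define
\[
\F(s)=\ff\bigl(\sx(\su(s)),\sw(\su(s))\bigr).
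\]
Since $\sx(\su(s))=\rho(1-s^2)$, part (3) follows from Step 1.

Differentiating $G(\sx(u),\sw(u),\sy(u),u)=0$ and using \eqref{eq:system},
we get
\[
\partial_xG\cdot\sx'+\partial_wG\cdot\sw'=0 .
\]
Here $\partial_wG=-y^\sigma+O(\ep)\neq0$. So $\sw'(u_*)=\sx'(u_*)=0$, and
hence $\F'(0)=0$.

\medskip\noindent\emph{Step 3: the solution away from $x_c$.}
By Lemma~\ref{lem:classical}, as $x\uparrow x_c$ the quantities $w^0(x)$,
$F^0(x)$, $t(x)$, $\theta(x)$ and $\sqrt{1-x/x_c}$ tend to $w_c$, $F^c$,
$y_c$, $u_c$ and $0$. Fix $\eta>0$ so small that at $x_1=x_c-2\eta$ they lie
inside all the open neighborhoods and tubes of Steps 1 and 2. We also
require $4\eta<x_c\min(1,s_0^2)$.

Let $\X=\{|x|\le x_c,\ |x-x_c|\ge\eta\}$. We solve $\Phi=0$ for
$(w,f)\in\C\times\A_{y_c}$, with $x$ as the parameter. The map
$x\mapsto(w^0(x),F^0(x))$ is continuous on $\X$, and
$(x,F^0(x))\in\cO_{y_c}$. The derivative of $\Phi_0$ there is
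\[
(\dot w,\dot f)\mapsto k(x,\cdot)\dot f-\dot w\,y^\sigma .
\]
Let $t=t(x)$. Since $|t|<y_c$, the operator $h\mapsto(h-h(t))/(y-t)$ is
bounded for the norm $\|\cdot\|_{y_c}$. By Lemma~\ref{lem:classical}(3) we
can thus write $k=(y-t)k_1$, where $k_1$ has finite norm and no zero in
$|y|\le y_c$. By Wiener's lemma $1/k_1$ has finite norm too. So the equation
$k\dot f-\dot wy^\sigma=y^\sigma h$ has the unique solution
\[
\dot w=-h(t),\qquad
\dot f=\frac{y^\sigma}{k_1}\cdot\frac{h-h(t)}{y-t},
\]
and the derivative is invertible.

Lemma~\ref{lem:ift} gives an analytic solution $(w(x),f(x))$ on a fixed
neighborhood of $\X$, within $O(\ep)$ of the uniform one, and with
$(x,f(x))\in\cO_{y_c}$. Fix $x_+\in(x_c,x_c+\eta)$ such that this
neighborhood contains
\[
\Delta_1=\{|x|<x_+,\ |x-x_c|>\eta\}.
\]
At $x=0$ we have $\Phi=\Phi_0$, so $f(0)=y$. The series defining $E$
converges uniformly, so the Taylor series of $(w,f)$ at $0$ solves the
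formal equation. By Proposition~\ref{prop:equation}, $f=F$.

\medskip\noindent\emph{Step 4: matching.}
Let $x$ range over a small fixed real interval about $x_1$. For small $\ep$
the point $(x,w(x),F(x))$ lies in the tube of Step 1, and it is a zero of
$\Phi$. Hence
\begin{equation}\label{eq:match}
F(x)=\ff(x,w(x)).
\end{equation}
Let $y$ range over a small fixed disc about $t(x_1)$, contained in
$|y|<y_c$. There the series $F(x,y)$ converges and equals
$F^0(x,y)+O(\ep)$. By \eqref{eq:D}, the value of $D_\ell F(x)$ at $y$ is
$\widehat D_\ell(y,F(x,y),F(x))$. In view of \eqref{eq:match}, the equation
$\Phi=0$ therefore says that
\begin{equation}\label{eq:oncurve}
G\bigl(x,w(x),y,F(x,y)\bigr)=0
\end{equation}
for all such $y$.

The function $y\mapsto\partial_uG(x,w(x),y,F(x,y))$ equals
$k(x,y)+O(\ep)$. So it has a zero $y_1=t(x)+O(\ep)$. Differentiating
\eqref{eq:oncurve} in $y$ shows that $\partial_yG$ vanishes at the same
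point. Thus, with $u_1=F(x,y_1)=\theta(x)+O(\ep)$, the point
$(x,w(x),y_1,u_1)$ solves \eqref{eq:system}. It lies in the tube of Step 2,
so $x=\sx(u_1)$ and $w(x)=\sw(u_1)$. Now $\sfs(u_1)^2=1-x/\rho$, and
$\sfs(u_1)=\sqrt{1-x/x_c}+O(\ep)$ because $\theta(x)<u_c$. Hence
$\sfs(u_1)=\sqrt{1-x/\rho}$ and $u_1=\su(\sqrt{1-x/\rho})$. By
\eqref{eq:match},
\begin{equation}\label{eq:local}
F(x)=\F\bigl(\sqrt{1-x/\rho}\bigr).
\end{equation}

For small $\ep$ the right side of \eqref{eq:local} is analytic on
$\Delta_2=\Delta\cap\{|x-x_c|<3\eta\}$, and the slit does not meet
$\Delta_1$. So $\Delta=\Delta_1\cup\Delta_2$, and
\[
\Delta_1\cap\Delta_2=\{|x|<x_+,\ \eta<|x-x_c|<3\eta\}.
\]
This set is connected and contains $x_1$. Therefore \eqref{eq:local} holds
on all of it and continues $F$ to $\Delta$. This proves (1) and (2).
\end{proof}

For a bounded analytic function $\Xi:\cO\to\C$, let $\|\Xi\|$ be its
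supremum norm.

\begin{coro}\label{cor:transfer}
For small $\ep$ there is a linear functional $L$, depending on $\phi$, such
that for every such $\Xi$ and every $n\ge1$,
\[
[x^n]\,\Xi(x,F(x))=\rho^{-n}n^{-5/2}
\bigl(L(\Xi)+O(\|\Xi\|n^{-1/2})\bigr).
\]
Moreover, $|L(\Xi)|\le C\|\Xi\|$ and $|L(\Xi)-L^0(\Xi)|\le C\ep\|\Xi\|$.
\end{coro}

\begin{proof}
The function $s\mapsto\Xi(\rho(1-s^2),\F(s))=\sum a_js^j$ is bounded by
$\|\Xi\|$ on $|s|<s_0$, and $a_1=0$. By Proposition~\ref{prop:sing}(3) and
Cauchy's estimate it is within $C\ep\|\Xi\|$ of the corresponding function
for the uniform model. So $L(\Xi)=3a_3/(4\sqrt\pi)$ satisfies the last two
bounds. With $z=x/\rho$, we have
\[
\Xi(x,F(x))=a_0+a_2(1-z)+a_3(1-z)^{3/2}+O\bigl(\|\Xi\|\,|1-z|^2\bigr)
\]
throughout a fixed disc of radius larger than $1$, slit along $[1,\infty)$.
The transfer theorem of Flajolet and Odlyzko \cite{FO} states that a
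function which is analytic on such a domain and bounded there by $|1-z|^2$
has coefficients $O(n^{-3})$, with a constant depending only on the domain.
Finally, $[z^n](1-z)^{3/2}=\frac3{4\sqrt\pi}n^{-5/2}+O(n^{-7/2})$.
\end{proof}

\section{Existence of the Limit}\label{sec:limit}

\subsection{Asymptotic Enumeration}

We return to the sphere, with the seed $O=N_r(o)$. Let $\G$ be an event that
is determined by $B_{r+1}$ and on which $|O|\le a$. The cluster
$\Gamma(T,S)$ determines $B_{r+1}$, so it makes sense to write
$\Gamma\in\G$. By Lemma~\ref{lem:split} and \eqref{eq:P},
\begin{equation}\label{eq:event}
\sum_{T\in\G}W(T)\,x^{|T|}=\Xi_\G(x,F(x)),\qquad
\Xi_\G=\sum_{\Gamma\in\G}\zeta(\Gamma)P_\Gamma .
\end{equation}
Here $P_\Gamma$ does not involve $y$. By Lemma~\ref{lem:analytic} and
\eqref{eq:sum}, the series $\Xi_\G$ converges uniformly on $\cO$, and
\begin{equation}\label{eq:Xi}
\|\Xi_\G\|\le2\Lambda^a,\qquad \|\Xi_\G-\Xi^0_\G\|\le2\Lambda^{a+1}\ep .
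\end{equation}
The second bound holds because $\Xi^0_\G$ consists of the terms with
$S=\emptyset$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $r=0$, $a=1$, and let $\G$ be the set of all triangulations.
Corollary~\ref{cor:transfer} gives
$W_n=\rho^{-n}n^{-5/2}(c+O(n^{-1/2}))$, where
\[
c=L(\Xi_\G)=L^0(\Xi^0_\G)+O(\ep).
\]
By \eqref{eq:classical}, $L^0(\Xi^0_\G)=c_0>0$. Choose $\ep_R$ so small that
all the preceding results apply, $|c|\ge c_0/2$ and $|\rho|\ge x_c/2$.
\end{proof}

For the rest of this section $\phi\ge0$. Then $W_n>0$ for large $n$, and so
$c$ and $\rho$ are positive. We write $\tau_n=\tau_n^\phi$, and consider
only $n$ so large that $W_n\ge\frac12c\rho^{-n}n^{-5/2}$.
Corollary~\ref{cor:transfer} and \eqref{eq:event} give
\begin{equation}\label{eq:prob}
\tau_n(\G)\le C\|\Xi_\G\|,\qquad \lim_{n\to\infty}\tau_n(\G)=L(\Xi_\G)/c .
\end{equation}

\subsection{Tightness}

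This step is needed only when the degrees are unbounded.

\begin{lemma}\label{lem:tight}
The family $\{\tau_n\}$ is tight.
\end{lemma}

\begin{proof}
Let $\G=\{|N_r(o)|\le a,\ \deg N_r(o)\ge d\}$. Each $\Gamma\in\G$ has
$e(\Gamma)\ge d/2$. Since \eqref{eq:sum} has one more factor
$\lambda^{e(\Gamma)}$ than Lemma~\ref{lem:analytic} requires,
$\|\Xi_\G\|\le2\Lambda^a\lambda^{-d/2}$. By \eqref{eq:prob},
\[
\tau_n\bigl(\deg N_r(o)\ge d\bigr)
\le\tau_n\bigl(|N_r(o)|>a\bigr)+C\Lambda^a\lambda^{-d/2}.
\]
We have $|N_0(o)|=1$ and $|N_{r+1}(o)|\le2\deg N_r(o)$. By induction on $r$,
each of the variables $\deg N_r(o)$ is tight. A bound on $\deg N_r(o)$
leaves finitely many possibilities for $B_{r+1}$, so bounds for all $r$
define a compact set of triangulations.
\end{proof}

\subsection{Taking the Limit}

By \eqref{eq:prob}, $\tau_n(B_{r+1}=B)$ converges for every $r$ and $B$.
These events are open and closed, and their probabilities determine a
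measure. With Lemma~\ref{lem:tight} and Prohorov's theorem, this shows that
$\tau_n$ converges weakly to a probability measure $\tau^\phi$. A finite
triangulation is an isolated point and has $\tau_n$-measure $0$ for large
$n$, so $\tau^\phi$ is supported on infinite triangulations. For
$\G=\{B_{r+1}=B\}$, Corollary~\ref{cor:transfer} and \eqref{eq:Xi} give
\[
|\tau^\phi(\G)-\tau^0(\G)|
=\Bigl|\frac{L(\Xi_\G)}c-\frac{L^0(\Xi^0_\G)}{c_0}\Bigr|\le C\Lambda^a\ep ,
\]
where $a$ is the number of vertices of $B$. This proves all of
Theorem~\ref{thm:limit} except one endedness.

\subsection{One Endedness}

We adapt the argument of \cite[Section 3.2]{AS}, where the exponent $5/2$ is
used to show that only one of several holes can be large. The weight does
not factor over the holes of a ball, so we apply the argument to the holes
of a cluster. Fix $r$ and $a$. Let $\U_j$ be the set of finite
triangulations in which $|O|\le a$ and $T\setminus O$ has two components
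with at least $j$ vertices each.

\begin{lemma}\label{lem:two}
$\lim_{j\to\infty}\limsup_{n\to\infty}\tau_n(\U_j)=0$.
\end{lemma}

\begin{proof}
Sum the formula of Lemma~\ref{lem:split} over all $T\in\U_j$ with $n$
vertices. The weights of the fillings are nonnegative, so replacing $\zeta$
by $|\zeta|$ gives an upper bound. Fix $d$. For the clusters with
$e(\Gamma)>d$ we forget the condition on the components.
Corollary~\ref{cor:transfer}, applied to the sum of
$|\zeta(\Gamma)|P_\Gamma$ over these clusters, bounds their contribution by
$C\Lambda^a\lambda^{-d}W_n$.

There are finitely many clusters with $e(\Gamma)\le d$, and each has at most
$d$ vertices and $d$ holes. The filling of a hole is connected and disjoint
from $O$, so it lies in one component of $T\setminus O$. If $T\in\U_j$, two
different fillings must therefore have at least $j'=(j-d)/d$ internal
vertices. Corollary~\ref{cor:transfer} with $\Xi=f_{p-2}$ gives
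$[x^m]Z_p\le C_p\rho^{-m}(m+1)^{-5/2}$. So the contribution of $\Gamma$ is
at most
\[
C_d\,\rho^{-n}\sum\prod_i(n_i+1)^{-5/2},
\]
where the sum is over the sizes $n_i$ of the fillings, which add up to
$n-n(\Gamma)$, and two of which are at least $j'$. The largest size is at
least $(n-d)/d$ and is determined by the others. Summing freely over the
others bounds the contribution by $C_d\,\rho^{-n}n^{-5/2}(j')^{-3/2}$ for
$j,n\ge2d$. Hence
\[
\limsup_{n\to\infty}\tau_n(\U_j)\le C\Lambda^a\lambda^{-d}+C_d\,(j')^{-3/2}.
\]
Let $j\to\infty$ and then $d\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:limit}]
Let $T'$ be a finite triangulation of the sphere and $H$ a component of
$T'\setminus O$. Both $H$ and its complement are connected, so the edges
between them are dual to a cycle. Consecutive edges along this cycle share a
triangle, so their ends in $H$ are equal or adjacent. Thus the vertices of
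$H$ adjacent to $O$ form a connected set. In other words, two vertices of
$N_{r+1}(o)\setminus O$ are in the same component of $T'\setminus O$ only if
they are joined within $N_{r+1}(o)\setminus O$.

Now let $T$ be infinite, with $|O|\le a$ and with two infinite components of
$T\setminus O$. By the last remark, every finite triangulation of the sphere
with the same ball $B_{r+j+2}$ as $T$ belongs to $\U_j$. So the set of such
$T$ lies in an open set whose finite members are all in $\U_j$. Its
$\tau^\phi$-measure is at most $\liminf_n\tau_n(\U_j)$ for every $j$, and
hence is $0$ by Lemma~\ref{lem:two}. Since $r$ and $a$ are arbitrary, the
limit is a.s.\ one ended.
\end{proof}

\section{Fluctuations}\label{sec:clt}

The last proof is a version of the quasi-powers argument of Hwang
\cite{Hwa}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Let $\ep=\ep_R/2$. For complex $z$ with $|z|<\ep^2$, the interaction
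$\phi_v\exp(zh_v)$ is $2\ep$-weak by \eqref{eq:convex}. Let $W_n(z)$ be its
partition function and $\rho(z)$ the corresponding number in
Theorem~\ref{thm:count}. The error term in that theorem is uniform, so for
large $n$ the analytic function $W_n(z)$ has no zero in the disc. The
function $\chi_n(z)=\log(W_n(z)/W_n(0))$, with $\chi_n(0)=0$, is then
analytic. It is the cumulant generating function of $\sum_vh_v$ under
$\tau^\phi_n$, and
\[
\operatorname{Re}\chi_n(z)=n\log|\rho(0)/\rho(z)|+O(1)
\]
uniformly. By the Borel--Carath\'eodory inequality, $\chi_n/n$ converges on
$|z|\le\ep^2/2$ to an analytic function $\chi$, and $\chi_n=n\chi+O(1)$
there. By Cauchy's estimate the same holds for the first three derivatives
near $0$. Put $\mu=\chi'(0)$ and $\nu=\chi''(0)$. For real $t$, Taylor's
formula gives
\[
\chi_n(it/\sqrt n)-it\mu\sqrt n\to-\nu t^2/2 ,
\]
and the theorem follows from L\'evy's continuity theorem.
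\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AMS} M. Albenque, L. M\'enard and G. Schaeffer, Local convergence
of large random triangulations coupled with an Ising model, \emph{Trans.
Amer. Math. Soc.} 374 (2021), 175--217.

\bibitem{AS} O. Angel and O. Schramm, Uniform infinite planar
triangulations, \emph{Comm. Math. Phys.} 241 (2003), 191--213.

\bibitem{BS} I. Benjamini and O. Schramm, Recurrence of distributional
limits of finite planar graphs, \emph{Electron. J. Probab.} 6 (2001),
no.~23.

\bibitem{Ber} O. Bernardi, On triangulations with high vertex degree,
\emph{Ann. Comb.} 12 (2008), 17--44.

\bibitem{BjSt} J. Bj\"ornberg and S. Stef\'ansson, Recurrence of bipartite
planar maps, \emph{Electron. J. Probab.} 19 (2014).

\bibitem{Bor} G. Borot, Formal multidimensional integrals, stuffed maps, and
topological recursion, \emph{Ann. Inst. Henri Poincar\'e D} 1 (2014),
225--264.

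\bibitem{BMJ} M. Bousquet-M\'elou and A. Jehanne, Polynomial equations with
one catalytic variable, algebraic series and map enumeration, \emph{J.
Combin. Theory Ser. B} 96 (2006), 623--672.

\bibitem{BCT} M. Bowick, S. Catterall and G. Thorleifsson, Minimal dynamical
triangulations of random surfaces, \emph{Phys. Lett. B} 391 (1997),
305--309.

\bibitem{Bud} T. Budzinski, Multi-ended Markovian triangulations and robust
convergence to the UIPT, arXiv:2110.15185.

\bibitem{BL} T. Budzinski and B. Louf, Local limits of uniform
triangulations in high genus, \emph{Invent. Math.} 223 (2021), 1--47.

\bibitem{DH} M. Drmota and E.-M. Hainzl, Singularly perturbed discrete
differential equations, arXiv:2603.19484.

\bibitem{DHW} M. Drmota, E.-M. Hainzl and N. Wormald, Asymptotic normality
of pattern occurrences in random maps, arXiv:2406.05501.

\bibitem{DNY} M. Drmota, M. Noy and G.-R. Yu, Universal singular exponents
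in catalytic variable equations, \emph{J. Combin. Theory Ser. A} 185 (2022).

\bibitem{FO} P. Flajolet and A. Odlyzko, Singularity analysis of generating
functions, \emph{SIAM J. Discrete Math.} 3 (1990), 216--240.

\bibitem{GW} Z. Gao and N. Wormald, Asymptotic normality determined by high
moments, and submap counts of random maps, \emph{Probab. Theory Related
Fields} 130 (2004), 368--376.

\bibitem{GN} O. Gurel-Gurevich and A. Nachmias, Recurrence of planar graph
limits, \emph{Ann. of Math.} 177 (2013), 761--781.

\bibitem{Hai} E.-M. Hainzl, Asymptotic normality of pattern counts in random
maps II, arXiv:2603.19485.

\bibitem{Hwa} H.-K. Hwang, On convergence rates in the central limit
theorems for combinatorial structures, \emph{European J. Combin.} 19 (1998),
329--343.

\bibitem{Kri} M. Krikun, Local structure of random quadrangulations,
arXiv:math/0512304.

\bibitem{LXZ} J. Liu, K. Xiang and L. Zou, Local weak convergence of uniform
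random fullerenes, arXiv:2612.14591.

\bibitem{Mal} V. A. Malyshev, Dynamical triangulation models with matter:
high temperature region, \emph{Comm. Math. Phys.} 226 (2002), 163--181.

\bibitem{MR} C. McDiarmid and B. Reed, On the maximum degree of a random
planar graph, \emph{Combin. Probab. Comput.} 17 (2008), 591--601.

\bibitem{She} S. Sheffield, Quantum gravity and inventory accumulation,
\emph{Ann. Probab.} 44 (2016), 3804--3848.

\bibitem{Ste} R. Stephenson, Local convergence of large critical multi-type
Galton--Watson trees and applications to random maps, \emph{J. Theoret.
Probab.} 31 (2018), 159--205.

\bibitem{Stu} B. Stufler, Local convergence of random planar graphs,
\emph{J. Eur. Math. Soc.} 25 (2023), 1--73.

\bibitem{Thu} W. P. Thurston, Shapes of polyhedra and triangulations of the
sphere, \emph{Geom. Topol. Monogr.} 1 (1998), 511--549.

\bibitem{Tut} W. T. Tutte, A census of planar triangulations, \emph{Canad.
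J. Math.} 14 (1962), 21--38.

\end{thebibliography}

\end{document}
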